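\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ft}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{set}[thm]{Setting}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\bP{\mathbf{P}}
\def\bH{\mathbb{H}}
\def\bV{\mathbb{V}}
\def\cE{\mathcal{E}}
\def\cO{\mathcal{O}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Fil{\mathrm{Fil}}
\def\ta{\tilde{\alpha}}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\res}{res}

\title{Monodromy along the boundary and the Shafarevich conjecture for hypersurfaces}
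\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Shafarevich conjecture predicts that over a number field, only finitely many smooth projective hypersurfaces of given dimension and degree have good reduction outside a finite set $S$ of places. In every dimension and every degree at least $3$, we prove this finiteness for the hypersurfaces that stay $S$-adically away from an explicit closed subset $\cE$ of the boundary of the GIT moduli space. The set $\cE$ consists of the semistable forms $F$ for which $e^F\,dx$ is exact. Such forms are highly singular. As $\cE$ can be nonempty, the full conjecture is not proved.

The main step shows that on every subvariety of the moduli space, the monodromy group drops along each boundary divisor not lying over $\cE$. It rests on Andr\'e's normality theorem, and needs no hypothesis of big monodromy.
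\end{abstract}

\section{Introduction}

\subsection{Background}
Let $K$ be a number field, and let $S$ be a finite set of places of $K$ containing the archimedean ones. The Shafarevich conjecture for hypersurfaces, formulated by Javanpeykar and Loughran \cite{JL}, says that up to isomorphism, only finitely many smooth hypersurfaces of given dimension and degree over $K$ have good reduction outside $S$.

For binary forms this is due to Birch and Merriman \cite{BM}, and for plane curves it follows from Faltings's theorem \cite{Fal83}. Andr\'e \cite{And96} treats quartic surfaces and cubic fourfolds, and \cite{JL} treats the hypersurfaces of Hodge level at most one. These results in positive dimension go through abelian varieties.

Less is known when no abelian variety is available. For large dimension and degree, Lawrence and Venkatesh \cite{LV} prove that the hypersurfaces over $\Q$ with good reduction outside $S$ are not Zariski dense in the parameter space. Ellenberg, Lawrence and Venkatesh \cite{ELV} prove that they are sparse when counted by height. To deduce finiteness from non-density, one has to repeat the argument on every subvariety of the moduli space. The monodromy group of such a subvariety is unknown, and it may be small.

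\subsection{Normality and monodromy on subvarieties}
For hypersurfaces in an abelian variety, Lawrence and Sawin \cite{LS} overcome this difficulty by twisting with rank one local systems. Sheaf convolution then gives big monodromy on all subvarieties at once; see also \cite{JKLM,KM}. Liu \cite{Liu} shows that for many twists, the monodromy group is normal in the generic convolution group. His model is the theorem of Andr\'e \cite{And92}, that the connected monodromy group of a variation of Hodge structure is normal in the generic Mumford--Tate group.

A projective space has no local system to twist with, but normality remains available. We use it to compare two monodromy groups without computing either: that of a subvariety of the moduli space, and that of one of its boundary divisors. If they have the same dimension, then every Hodge substructure at a very general point of the divisor persists in the interior. We contradict this with a Grothendieck residue.

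Once the monodromy drops, the boundary divisor splits into many components in a finite \'etale cover, and Schmidt's subspace theorem applies. This last step follows the method of Corvaja and Zannier \cite{CZ02,CZ04}, developed further by Levin \cite{Lev} and by Ru and Vojta \cite{RV}. Splitting the boundary in a cover is used in \cite{CZ02} for curves, and by Faltings \cite{Fal02} for certain surfaces. Covers coming from level structures are used in \cite{ELV}.

\subsection{Statements}
\begin{set}\label{set:main}
Fix integers $n\ge2$ and $d\ge3$. Let $V$ be the space of forms of degree $d$ in $x_1,\dots,x_n$. Let $\Delta\in\Z[V]$ be the discriminant, and let $U=\{\Delta\ne0\}\subset V$. Let $\bar M=\Proj\Q[V]^{\SL_n}$ be the GIT moduli space. Its affine open subset $M=\{\Delta\neq0\}$ is the coarse moduli space of smooth hypersurfaces of degree $d$ in $\bP^{n-1}$. A semistable form $F$ defines a point $[F]\in\bar M$. Set
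\[U(\cO_{K,S})=\{F\in V(\cO_{K,S})\mid \Delta(F)\in\cO_{K,S}^\times\}.\]
\end{set}

When $\cO_{K,S}$ is principal, every hypersurface with good reduction outside $S$ is defined, in suitable coordinates, by an element of $U(\cO_{K,S})$.

\begin{df}\label{df:exact}
A form $F\in\C[x_1,\dots,x_n]$ is \emph{exact} if there are polynomials $A_1,\dots,A_n$ with
\[e^F=\sum_{i=1}^n\frac{\partial}{\partial x_i}\big(A_ie^F\big).\]
Let $\cE\subset\bar M$ be the set of points defined by semistable exact forms.
\end{df}

By Lemma \ref{lm:closed}, $\cE$ is Zariski closed, defined over $\Q$ and disjoint from $M$. Choose invariants $J_0,\dots,J_q\in\Z[V]^{\SL_n}$ of a common degree that embed $\bar M$ into $\bP^q$, such that $J_0$ is a power of $\Delta$ and $\cE=\{J_0=\dots=J_s=0\}$ for some $s\le q$. For $F\in U(K)$, set
\[h(F)=\sum_v\log\max_{i\le q}|J_i(F)|_v,\qquad
\lambda_{\cE,v}(F)=\log\frac{\max_{i\le q}|J_i(F)|_v}{\max_{i\le s}|J_i(F)|_v}\ge0.\]
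Thus $h(F)$ is the height of $[F]$, and $\lambda_{\cE,v}(F)$ measures its $v$-adic proximity to $\cE$.

\begin{thm}\label{thm:main}
There is a constant $C$ such that for every $F\in U(\cO_{K,S})$,
\begin{equation}\label{eq:main}
h(F)\le C\Big(1+\sum_{v\in S}\lambda_{\cE,v}(F)\Big).
\end{equation}
In particular, each of the following sets meets only finitely many $\GL_n(K)$-orbits.
\begin{enumerate}
\item\label{it:nbhd} The set of $F\in U(\cO_{K,S})$ with $[F]\notin B_v$ for all $v\in S$, where $B_v$ is any given neighborhood of $\cE(K_v)$ in $\bar M(K_v)$.
\item\label{it:subvar} The set of $F\in U(\cO_{K,S})$ with $[F]$ in a given closed subvariety of $\bar M_{\bar\Q}$ disjoint from $\cE$.
\end{enumerate}
\end{thm}

\begin{rk}
\begin{enumerate}
\item The set $\cE$ lies in the boundary, and the $B_v$ may be arbitrarily small. No subvariety of $M$ is discarded.
\item By Proposition \ref{prop:minexp}, an exact form defines a hypersurface of minimal exponent less than $n/d$. In particular, it has a singular point of multiplicity greater than $d/n$ at which the Hessian has rank less than $2n/d$. By Example \ref{eg:power}, the condition on the minimal exponent is not sufficient for exactness.
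\item The constant $C$ depends on $n,d,K,S$ and the $J_i$. The proof does not make it effective.
\end{enumerate}
\end{rk}

Part \ref{it:subvar} gives complete finiteness for families with many parameters. Set
\[c(n,d)=\max\left\{\binom{\lceil d/n\rceil+n-2}{n-1}-(n-1),\ \ 1+\binom{n-\lfloor 2n/d\rfloor}{2}\right\}.\]
For fixed $n$, the ratio $c(n,d)/\dim M$ tends to $n^{1-n}>0$ as $d\to\infty$.

\begin{cor}\label{cor:linear}
Let $P$ be a general linear system over $\bar\Q$ of hypersurfaces of degree $d$ in $\bP^{n-1}$, with $\dim P<c(n,d)$. Then every set of integral points of $P\setminus\{\Delta=0\}$ is finite.
\end{cor}

For discriminants of linear systems on curves, compare \cite{CGMP}. We now state the geometric input. In Section \ref{sec:level} we construct a finite cover $\tilde M\to M_{\bar\Q}$ carrying a polarized variation of Hodge structure $\bH$. The monodromy groups below are those of $\bH$, in the sense of Definition \ref{df:mon}.

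\begin{thm}\label{thm:drop}
Let $\bar Z$ be a smooth, connected, projective complex variety, and let $Z\subset\bar Z$ be the complement of a simple normal crossing divisor. Let $Z\to\tilde M$ be a morphism inducing a morphism $\varphi:\bar Z\to\bar M$. Let $D$ be an irreducible component of $\bar Z\setminus Z$ with $\varphi(D)\cap M=\emptyset$ and $\varphi(D)\not\subset\cE$. Then
\[\dim\Mon(D)<\dim\Mon(Z).\]
\end{thm}

Theorem \ref{thm:main} falls short of the Shafarevich conjecture, because $\cE$ can be nonempty (Example \ref{eg:septic}). For the same reason, it does not recover the non-density theorem of \cite{LV}. Our proof shows that the full conjecture would follow from Theorem \ref{thm:drop} without the hypothesis $\varphi(D)\not\subset\cE$. We do not know whether that hypothesis can be removed.

\subsection*{Notation and conventions}
Fix an embedding $\bar\Q\subset\C$. Absolute values on number fields are normalized so that the product formula holds and heights do not depend on the field. For a Cartier divisor $D$ on a projective variety, $h_D$ is an associated height and the $\lambda_{D,v}$ are local heights \cite[Ch.~2]{BG}. Homology and cohomology have rational coefficients unless otherwise indicated. Hodge filtrations are denoted by $\Fil$.

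\section{Recollections}
The facts in this section are classical.

\subsection{Variations of Hodge structure}
Let $\bV$ be a polarized variation of integral Hodge structure on a smooth, connected complex variety $Z$.

\begin{df}\label{df:mon}
Let $\Gamma$ be the image of the monodromy representation of $\bV$, and let $\Mon(Z)$ be its Zariski closure. Suppose that $Z$ is the complement of a simple normal crossing divisor in a smooth projective variety. Let $D$ be a component of this divisor, and let $D^\circ\subset D$ be the complement of the other components. Let $T_D$ be a tubular neighborhood of $D^\circ$ in $Z\cup D^\circ$. Let $\Gamma_D\subset\Gamma$ be the image of $\pi_1(T_D\setminus D^\circ)$, and let $\Mon(D)$ be its Zariski closure.
\end{df}

The local monodromy around $D$ is a central element of $\Gamma_D$.

\begin{ft}[{Deligne, Andr\'e \cite{And92}}]\label{ft:andre}
The identity component $\Mon(Z)^0$ is semisimple. For $z$ outside a countable union of strict closed analytic subsets of $Z$, it is a normal subgroup of the Mumford--Tate group $\MT(\bV_z)$.
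\end{ft}

\begin{ft}[{Borel, Griffiths, Schmid; see \cite[Sec.~4 and 7]{Sch}}]\label{ft:schmid}
\hfill
\begin{enumerate}
\item\label{it:ext} The local monodromy around $D$ is quasi-unipotent. If it is trivial, then $\bV$ extends to a polarized variation of Hodge structure on $Z\cup D^\circ$.
\item\label{it:fixed} A global flat endomorphism of $\bV_\Q$ that respects the Hodge structure at one point of $Z$ respects it at every point.
\end{enumerate}
\end{ft}

\begin{ft}[{\cite[Ch.~11]{PS}}]\label{ft:sp}
Let $(Y_t)$ be a flat projective family over a disc, smooth for $t\ne0$. Then the specialization map from $H^i(Y_0)$ to the limit mixed Hodge structure of $H^i(Y_t)$ is a morphism of mixed Hodge structures. If the monodromy is trivial, then the variation $H^i(Y_t)$ extends over the disc, and the limit is its fiber at $0$.
\end{ft}

The fiber $Y_0$ may be arbitrarily singular here, since specialization factors through the cohomology of the central fiber of a semistable reduction.

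\subsection{Cohomology of hypersurfaces}
Let $N\ge4$ be a multiple of $d$, and write $N=ad$ and $k=N-1$. Let $G$ be a nonzero form of degree $d$ in $z_1,\dots,z_N$, defining $Y\subset\bP^k$. Set
\[\Omega=\sum_i(-1)^{i-1}z_i\,dz_1\wedge\dots\wedge\widehat{dz_i}\wedge\dots\wedge dz_N.\]
When $Y$ is smooth, let $\langle-,-\rangle$ be the cup product pairing on $H^{k-1}_{\rm prim}(Y)$, and let $\res:H^k(\bP^k\setminus Y,\C)\to H^{k-1}_{\rm prim}(Y,\C)$ be the residue isomorphism.

\begin{ft}\label{ft:griffiths}
\hfill
\begin{enumerate}
\item\label{it:forms} \textup{(\cite{Gri})} The algebraic $k$-forms on $\bP^k\setminus Y$ are the $P\Omega/G^j$, with $j\ge a$ and $P$ homogeneous of degree $jd-N$. The exact ones are spanned by the $(G\,\partial_iA-jA\,\partial_iG)\Omega/G^{j+1}$, with $A$ homogeneous of degree $jd-N+1$.
\item\label{it:jac} \textup{(\cite{Gri})} Assume that $Y$ is smooth. Then $\Fil^{k-j}H^{k-1}_{\rm prim}(Y,\C)$ consists of the classes $\res(P\Omega/G^j)$. This identifies the corresponding graded piece with the part of degree $jd-N$ of the Jacobian ring $R(G)=\C[z]/(\partial_1G,\dots,\partial_NG)$. In particular, $\Fil^{k-a}$ is a line, spanned by $\res(\Omega/G^a)$.
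\item\label{it:cg} \textup{(\cite{CG})} There is a constant $\kappa\ne0$, depending only on $N$ and $d$, with the following property. If $Y$ is smooth and $P$ is homogeneous of degree $N(d-2)$, then
\[\Big\langle\res\frac{\Omega}{G^a},\ \res\frac{P\Omega}{G^{N-a}}\Big\rangle
=\kappa\cdot\mathrm{Res}_0\frac{P\,dz_1\wedge\dots\wedge dz_N}{\partial_1G\cdots\partial_NG}.\]
\item\label{it:trans} \textup{(Transformation law, \cite[Ch.~5]{GH})} If $\partial_iG=\sum_jb_{ij}z_j$ for all $i$, then the Grothendieck residue in Part \ref{it:cg} equals $1$ for $P=\det(b_{ij})$.
\end{enumerate}
\end{ft}

\subsection{Integral points}
Let $Z$ be a variety over $\bar\Q$. A subset of $Z(\bar\Q)$ is \emph{integral} if it consists of $\cO_{L,T}$-points of some finite type model of $Z$, for one number field $L$ and one finite set of places $T$. A sequence in an irreducible variety is \emph{generic} if every strict closed subset contains only finitely many of its terms. By Noetherianity, every sequence has a subsequence that is generic in some irreducible closed subvariety.

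\begin{ft}\label{ft:integral}
Let $\Sigma\subset Z(\bar\Q)$ be integral.
\begin{enumerate}
\item\label{it:functor} The image of $\Sigma$ under a morphism is integral, and so is its intersection with a closed subvariety. If $Z'\to Z$ is proper, and an isomorphism over an open subset containing $\Sigma$, then the preimage of $\Sigma$ is integral.
\item\label{it:cw} \textup{(Chevalley--Weil and Hermite)} The preimage of $\Sigma$ under a finite \'etale morphism is integral.
\item\label{it:local} Let $D$ be a Cartier divisor on a projective compactification of $Z$, with support disjoint from $Z$. For $L$ and $T$ large enough, $h_D=\sum_{w\in T}\lambda_{D,w}+O(1)$ on $\Sigma$.
\end{enumerate}
\end{ft}

\begin{ft}[{Subspace theorem, \cite[Ch.~7]{BG}}]\label{ft:subspace}
Let $T$ be a finite set of places of a number field $L$. For $w\in T$, let $l_{w,1},\dots,l_{w,u}$ be linearly independent linear forms over $L$ in $u$ variables. Then for $y\in\bP^{u-1}(L)$ outside a finite union of hyperplanes,
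\[\sum_{w\in T}\sum_{i=1}^u\log\frac{\max_j|y_j|_w}{|l_{w,i}(y)|_w}\le(u+1)h(y).\]
\end{ft}

\section{Exact forms}

\subsection{Suspension and basic properties}
From now on, fix an integer $m\ge2$ such that $N=n+m$ is divisible by $d$. Keep the notation $N=ad$ and $k=N-1$. For $F\in V(\C)$, define its \emph{suspension}
\[G_F=F(x_1,\dots,x_n)+y_1^d+\dots+y_m^d.\]
Write $z=(x,y)$, and let $Y_F\subset\bP^k$ be the hypersurface $G_F=0$. Its singular points are the $(x:0)$ with $x$ a singular point of $F=0$. So $Y_F$ is always reduced, and it is smooth if and only if $F\in U$.

\begin{lm}\label{lm:exact}
A form $F\in V(\C)$ is exact if and only if the class of $\Omega/G_F^a$ in $H^k(\bP^k\setminus Y_F,\C)$ is zero.
\end{lm}
\begin{proof}
For a polynomial $f$, let $C(f)$ be the quotient of the polynomial ring by the sum of the images of the operators $\partial_i+\partial_if$. Then $F$ is exact if and only if $1=0$ in $C(F)$. Write $G=G_F$. One has $C(G)=C(F)\otimes C(y^d)^{\otimes m}$. Moreover $1\ne0$ in $C(y^d)$, as the operator $\partial_y+dy^{d-1}$ raises degrees by $d-1$. So $F$ is exact if and only if $1=0$ in $C(G)$. Set $D_i=\partial_i+\partial_iG$.

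For $P$ homogeneous of degree $jd-N$, let $\theta(P)$ be the class of $(-1)^j(j-1)!\,P\Omega/G^j$, and extend $\theta$ linearly. By Fact \ref{ft:griffiths} \ref{it:forms}, $\theta(D_iA)=0$ for $A$ homogeneous of degree $1$ modulo $d$. If $1=\sum_iD_iA_i$, then one may discard the components of the $A_i$ of all other degrees. Hence $\theta(1)=0$.

Conversely, assume $1\ne0$ in $C(G)$. Choose a linear form $l$ on $\C[z]$ that kills the images of the $D_i$, with $l(1)\ne0$. For $P$ of degree $jd-N$, Euler's identity gives
\[\sum_iD_i(z_iP)=jd\,P+d\,GP,\]
so $l(GP)=-j\,l(P)$. Therefore, the rule $P\Omega/G^j\mapsto(-1)^jl(P)/(j-1)!$ is a well-defined linear form on algebraic $k$-forms. By Fact \ref{ft:griffiths} \ref{it:forms}, it kills the exact ones. It does not kill $\Omega/G^a$. As $\bP^k\setminus Y_F$ is smooth and affine, algebraic forms compute its cohomology, and the class of $\Omega/G^a$ is nonzero.
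\end{proof}

\begin{lm}\label{lm:closed}
The exact forms constitute a $\GL_n$-stable Zariski closed subset of $V$, defined over $\Q$ and disjoint from $U$. Hence $\cE$ is closed in $\bar M$, defined over $\Q$ and disjoint from $M$.
\end{lm}
\begin{proof}
By Definition \ref{df:exact}, this set is stable under $\GL_n(\C)$ and $\mathrm{Aut}(\C)$. By Lemma \ref{lm:exact} and Fact \ref{ft:griffiths} \ref{it:jac}, it is disjoint from $U$.

Let $B\subset V$ be an irreducible subvariety. Over a dense open subset of $B$, the spaces $H^k_{\rm dR}(\bP^k\setminus Y_F)$ form an algebraic vector bundle \cite[II, Sec.~6]{Del}, of which $\Omega/G_F^a$ is a section. By Noetherian induction, the set of exact forms is constructible. Its complement is open in the classical topology, because a nonzero period of $\Omega/G_F^a$ over a compact cycle stays nonzero when $F$ moves slightly. So it is Zariski closed. Finally, a GIT quotient map sends invariant closed subsets to closed subsets.
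\end{proof}

\begin{rk}\label{rk:milnor}
By \cite[Ch.~6, Sec.~2]{Dim}, a nonzero form $F$ is exact if and only if $dx_1\wedge\dots\wedge dx_n/dF$ is an exact differential form on the Milnor fiber $\{F=1\}$. Walther \cite{Wal} studies this class in connection with Bernstein--Sato polynomials. We use this description only in the examples.
\end{rk}

\subsection{Singularities of exact forms}
For an effective divisor $X$ on a smooth variety, let $\ta_p(X)$ be Saito's minimal exponent at $p\in X$. It is infinite if $X$ is smooth at $p$. Set $\ta(X)=\min_p\ta_p(X)$.

\begin{ft}[{\cite{Sai93,Sai94}; see also \cite{MP}}]\label{ft:saito}
\hfill
\begin{enumerate}
\item\label{it:ts} The log canonical threshold is $\min\{1,\ta\}$. The minimal exponent is additive for sums of functions in disjoint sets of variables. In particular, if $X$ has multiplicity $e$ and Hessian of rank $\rho$ at a singular point $p$, then $\ta_p(X)\ge\max\{1/e,\rho/2\}$.
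\item\label{it:FP} If $X$ is reduced, then the Hodge filtration of $\cO(*X)$ satisfies $\Fil_j\cO(*X)=\cO((j+1)X)$ for $0\le j\le\ta(X)-1$.
\end{enumerate}
\end{ft}

The threshold $n/d$ in the next statement is the one found by Park \cite{Par} in his study of GIT stability and limit Hodge structures.

\begin{prop}\label{prop:minexp}
Let $F\in V(\C)$ be nonzero, defining $X\subset\bP^{n-1}$. If $\ta(X)\ge n/d$, then $F$ is not exact.
\end{prop}
\begin{proof}
Write $Y=Y_F$. By Fact \ref{ft:saito} \ref{it:ts}, one has $\ta(Y)=\ta(X)+m/d\ge a$. By Fact \ref{ft:saito} \ref{it:FP}, the complex
\[\Omega^{k-a+1}_{\bP^k}(Y)\to\dots\to\Omega^{k-1}_{\bP^k}((a-1)Y)\to\Omega^k_{\bP^k}(aY),\]
ending in degree $k$, is a step of the Hodge filtration of the de Rham complex of $\cO(*Y)$. By Saito's strictness theorem \cite{Sai90}, its $k$-th hypercohomology injects into $H^k(\bP^k\setminus Y,\C)$.

By Bott's formula, the terms have no higher cohomology. The term in degree $k-1$ has no global section, since $(a-1)d=k+1-d\le k-1$. So this hypercohomology is $H^0(\Omega^k_{\bP^k}(aY))$, the line spanned by $\Omega/G_F^a$. Lemma \ref{lm:exact} concludes.
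\end{proof}

\begin{eg}\label{eg:power}
Let $F=f^e$, where $f$ is a smooth form of degree at least $2$. The Milnor fiber of $F$ is a disjoint union of $e$ copies of that of $f$. By Remark \ref{rk:milnor}, $F$ is not exact. Yet if $e\ge2$ and $\deg f<n$, then its minimal exponent $1/e$ is less than $n/d$.
\end{eg}

\begin{eg}\label{eg:septic}
The set $\cE$ is nonempty for $(n,d)=(3,7)$. Consider Freudenburg's polynomials \cite{Fre}
\[f=xz-y^2,\qquad g=zf^2+2x^2yf+x^5,\qquad r=x^3+yf.\]
They satisfy $xg=f^3+r^2$, and $\C[x,y,z][1/f]=\C[f^{\pm1},g,x,r]/(xg-f^3-r^2)$. So the Milnor fiber $\{fg=1\}$ is $\Spec\C[f^{\pm1},r]$, whose $H^2$ vanishes. Thus $fg$ is exact.

The same presentation shows that the quintic $g=0$ is irreducible, and smooth away from the double point $(0:0:1)$. Suppose that in some coordinates $x_1,x_2,x_3$, all monomials of $g$ have weight $\le0$, for weights $w_1\ge w_2\ge w_3$ with sum zero. Some monomial does not involve $x_3$, so $w_2\le0$. Some monomial is divisible by $x_1^3$, so $w_1-2w_2=3w_1+2w_3\le0$. Hence all $w_i$ vanish, and $g$ is stable. As $f$ is semistable, $fg$ is stable.
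\end{eg}

\section{Approximation to boundary divisors}\label{sec:approx}
In this section, $\bar Z$ is a smooth, connected, projective variety of dimension $r\ge1$ over $\bar\Q$. Let $Z\subset\bar Z$ be the complement of a simple normal crossing divisor, and let $D$ be a component of this divisor. Let $\bV$ be a polarized variation of integral Hodge structure on $Z_\C$. Assume
\[\dim\Mon(D)<\dim\Mon(Z).\]

\subsection{Splitting the boundary}
\begin{lm}\label{lm:split}
For every integer $\nu_0$, there is a connected, finite \'etale Galois cover of $Z$ with the following property. Let $\pi:Z'\to\bar Z$ be the normalization of $\bar Z$ in this cover. Then $\pi^*D=E_1+\dots+E_\nu$ with $\nu\ge\nu_0$, where the $E_j$ are pairwise disjoint effective Cartier divisors, permuted transitively by the Galois group.
\end{lm}
\begin{proof}
Fix a prime $\ell$, and consider the $\ell$-adic closures $\hat\Gamma_D\subset\hat\Gamma$. If the index were finite, then $\Mon(D)$ would have finite index in $\Mon(Z)$. So it is infinite. For $i$ large, the image of $\Gamma_D$ modulo $\ell^i$ therefore has index $\nu\ge\nu_0$ in that of $\Gamma$. Take the Galois cover defined by the latter finite group. It descends to $\bar\Q$.

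The preimage of $T_D\setminus D^\circ$ has $\nu$ connected components, so $\pi^{-1}(D)$ has $\nu$ irreducible components. Near a point above $D$, the variety $Z'$ is analytically a quotient of a cover $(t_1,\dots,t_r)\mapsto(t_1^{e_1},\dots,t_r^{e_r})$ of a polydisc, in which $D$ is a single coordinate hyperplane. So $\pi^{-1}(D)$ is locally irreducible, and its components are disjoint. Let the $E_j$ be the connected components of the Cartier divisor $\pi^*D$.
\end{proof}

\subsection{The height of the boundary is small}
\begin{prop}\label{prop:approx}
Let $A$ be a big divisor on $\bar Z$. Let $(p_i)$ be a generic sequence in $Z(\bar\Q)$ whose terms form an integral set. Then for every $\varepsilon>0$,
\[h_D(p_i)\le\varepsilon\,h_A(p_i)+O(1).\]
\end{prop}
\begin{proof}
Choose a divisor $H$ with $H$ and $H+D$ very ample. By Kodaira's lemma, $cA-H$ is linearly equivalent to an effective divisor for some integer $c>0$. So $h_H\le c\,h_A+O(1)$ along a generic sequence, and one may assume $A=H$.

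Fix an integer $b>4/\varepsilon$. By Lemma \ref{lm:split}, choose $\pi:Z'\to\bar Z$ with
\begin{equation}\label{eq:nu}
\nu>2rb(1+b)^{r-1}\,\frac{H^{r-1}\cdot D}{H^r}.
\end{equation}
The divisor $H'=\pi^*H$ is ample. Let $E$ be one of the $E_j$. By Galois symmetry,
\[\frac{H'^{\,r-1}\cdot E}{H'^{\,r}}=\frac{H^{r-1}\cdot D}{\nu\,H^r}.\]

We claim that for $e$ large,
\begin{equation}\label{eq:half}
h^0(Z',eH'-beE)\ge\tfrac12\,h^0(Z',eH').
\end{equation}
As the $E_j$ are disjoint, $\cO(E)|_E=\pi^*\cO(D)|_E$. The pullbacks of general members of $|H|$ and $|H+D|$ contain no associated point of $E$. So for $0\le i<be$, there are injections
\[\cO_E(eH'-iE)\hookrightarrow\cO_E((e+i)H')\hookrightarrow\cO_E(e(1+b)H').\]
Filtering by the order of vanishing along $E$, one gets
\begin{align*}
h^0(eH')-h^0(eH'-beE)&\le be\cdot h^0\big(E,e(1+b)H'\big)\\
&=b(1+b)^{r-1}\frac{H'^{\,r-1}\cdot E}{(r-1)!}\,e^r+O(e^{r-1}).
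\end{align*}
Since $h^0(eH')=H'^{\,r}e^r/r!+O(e^{r-1})$, the claim follows from \eqref{eq:nu}.

Fix such an $e$, with $eH'$ very ample, and set $u=h^0(eH')$. By \eqref{eq:half}, for every $j$ there is a basis $\mathcal B_j$ of $H^0(Z',eH')$, at least half of whose elements vanish on $beE_j$.

Lift $p_i$ to $p'_i\in Z'$. The sequence $(p'_i)$ is generic. By Fact \ref{ft:integral} \ref{it:cw}, its terms are defined over one number field $L$. Enlarge $L$ so that $\pi$, the $E_j$ and the $\mathcal B_j$ are defined over it. By Fact \ref{ft:integral} \ref{it:local}, there is a finite set $T$ of places of $L$ with
\[h_D(p_i)=\sum_{w\in T}\sum_{j=1}^\nu\lambda_{E_j,w}(p'_i)+O(1).\]
For given $i$ and $w$, let $j(w)$ be an index maximizing $\lambda_{E_j,w}(p'_i)$. Because the $E_j$ are disjoint, the other terms are bounded independently of $i$. Hence
\[\frac u2\,be\cdot h_D(p_i)\le\sum_{w\in T}\ \sum_{\sigma\in\mathcal B_{j(w)}}\lambda_{\mathrm{div}(\sigma),w}(p'_i)+O(1)\]
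for all large $i$. There are finitely many possible functions $w\mapsto j(w)$. For each of them, apply Fact \ref{ft:subspace} to the embedding $Z'\subset\bP^{u-1}$ given by $|eH'|$. No hyperplane contains $Z'$, so the exceptional hyperplanes contain only finitely many terms $p'_i$. Thus the right hand side is at most $(u+1)e\,h_H(p_i)+O(1)$. Therefore, $h_D(p_i)\le(4/b)\,h_H(p_i)+O(1)$.
\end{proof}

\section{Main results}
Let $\bH$ be the polarized variation of Hodge structure on $U_\C$ with fibers $\bH_F=H^{k-1}_{\rm prim}(Y_F,\Z)$.

\subsection{Degenerations create Hodge substructures}
\begin{thm}\label{thm:degeneration}
Let $(F_t)$ be a holomorphic family in $V(\C)$ over a disc, with $F_t\in U$ for $t\ne0$. Assume that $F_0\notin U$, and that $F_0$ is not exact. Assume that $\bH$ has trivial monodromy on the punctured disc. Then the limit Hodge structure has a rational Hodge substructure $W$, whose parallel transport to $\bH_{F_t}\otimes\Q$ is not a Hodge substructure for any small $t\ne0$.
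\end{thm}

The idea is as follows. If $W$ stayed a Hodge substructure, then a Grothendieck residue could be computed from periods over cycles avoiding the singular fiber. Those periods are holomorphic at $t=0$, whereas the residue has a pole.

\begin{proof}
Write $G_t=G_{F_t}$ and $Y_t=Y_{F_t}$. After a linear change of the $x_i$, the point $(1:0:\dots:0)$ is singular on $Y_0$.

\emph{Step 1: construction of $W$.} For every hypersurface $Y\subset\bP^k$, the restriction $H^k(\bP^k)\to H^k(Y)$ is injective. The duality $H_k(\bP^k\setminus Y)\cong H^k(\bP^k,Y)$ thus gives an isomorphism
\[\beta_Y:H_k(\bP^k\setminus Y)\xrightarrow{\sim}H^{k-1}(Y)/H^{k-1}(\bP^k).\]
When $Y$ is smooth, identify the target with $H^{k-1}_{\rm prim}(Y)$. Then
\begin{equation}\label{eq:period}
\langle\beta_Y(\gamma),\res\xi\rangle=c_0\int_\gamma\xi
\end{equation}
for every algebraic $k$-form $\xi$ on $\bP^k\setminus Y$, where $c_0\ne0$ depends only on $k$.

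Let $W$ be the image of the specialization map
\[H^{k-1}(Y_0)/H^{k-1}(\bP^k)\to H^{k-1}(Y_t)/H^{k-1}(\bP^k).\]
By Fact \ref{ft:sp}, it is a Hodge substructure of the limit. In particular, the pairing is nondegenerate on $W$.

Choose a closed regular neighborhood $Q$ of $Y_0$ in $\bP^k$. For $t$ small one has $Y_t\subset Q$, and specialization is the restriction $H^{k-1}(Y_0)=H^{k-1}(Q)\to H^{k-1}(Y_t)$. Every class in $H_k(\bP^k\setminus Y_0)$ is represented by a cycle $\gamma$ in $\bP^k\setminus Q$. By naturality of duality, $\beta_{Y_0}(\gamma)$ specializes to $\beta_{Y_t}(\gamma)$. So there are fixed cycles $\gamma_1,\dots,\gamma_l$ in $\bP^k\setminus Q$, such that the flat sections $\beta_i=\beta_{Y_t}(\gamma_i)$ form a basis of $W$. Their Gram matrix is constant and invertible. Hence there are constants $g_{ij}$, independent of $t$, with
\begin{equation}\label{eq:gram}
\langle\omega,\eta\rangle=\sum_{i,j}g_{ij}\,\langle\beta_i,\omega\rangle\,\langle\beta_j,\eta\rangle
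\qquad\text{for all }\omega\in W_\C,\ \eta\in\bH_{F_t}\otimes\C.
\end{equation}

\emph{Step 2: the extreme class.} Suppose that $W$ is a Hodge substructure at each point of a sequence of nonzero parameters tending to $0$. From now on, $t$ runs through this sequence. Set $\omega_t=\res(\Omega/G_t^a)$. One has a decomposition of Hodge structures $\bH_{F_t}\otimes\Q=W\oplus W^\perp$. By Fact \ref{ft:griffiths} \ref{it:jac}, $\omega_t$ spans a step of the Hodge filtration. So $\omega_t$ lies in $W_\C$ or in $W_\C^\perp$.

As $F_0$ is not exact, Lemma \ref{lm:exact} gives a cycle $\gamma$ in $\bP^k\setminus Q$ with $\int_\gamma\Omega/G_0^a\ne0$. By continuity and \eqref{eq:period}, $\langle\beta_{Y_t}(\gamma),\omega_t\rangle\ne0$ for $t$ small. Since $\beta_{Y_t}(\gamma)\in W$, one gets $\omega_t\in W_\C$.

\emph{Step 3: a dual class with small periods.} Write $\partial_iG_t=\sum_jb_{ij}(t)z_j$ as follows. The monomial $z_1^{d-1}$ is put in the term $j=1$. Every other monomial is put in the term given by the last variable dividing it. The $b_{ij}(t)$ are forms of degree $d-2$ depending holomorphically on $t$, and
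\[b_{i1}(t)=\partial_iG_t(1,0,\dots,0)\,z_1^{d-2}.\]
Since $(1:0:\dots:0)$ is singular on $Y_0$, the first column of $(b_{ij}(0))$ vanishes. So $P_t=\det(b_{ij}(t))$ tends to $0$ as $t\to0$. Set $\eta_t=\res(P_t\Omega/G_t^{N-a})$.

By Fact \ref{ft:griffiths} \ref{it:cg} and \ref{it:trans}, one has $\langle\omega_t,\eta_t\rangle=\kappa$. By Step 2, \eqref{eq:period} and \eqref{eq:gram},
\[\kappa=c_0^2\sum_{i,j}g_{ij}\int_{\gamma_i}\frac{\Omega}{G_t^a}\int_{\gamma_j}\frac{P_t\,\Omega}{G_t^{N-a}}.\]
The cycles are compact and disjoint from $Y_0$. So in each term, the first integral stays bounded and the second tends to $0$. This contradicts $\kappa\ne0$.
\end{proof}

\subsection{Monodromy drops along the boundary}\label{sec:level}
The group $\GL_n$ acts on $\bP^k$ through the variables $x_i$. This makes $\bH$ a $\GL_n$-equivariant variation on $U$. As $d\ge3$, the stabilizers of points of $U$ are finite.

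\begin{lm}\label{lm:faithful}
For $F\in U(\C)$, the stabilizer of $F$ in $\GL_n(\C)$ acts faithfully on $\bH_F/3\bH_F$.
\end{lm}
\begin{proof}
Let $g$ act trivially. As $g$ has finite order, it acts trivially on $\bH_F$ by Minkowski's lemma. By Fact \ref{ft:griffiths} \ref{it:jac}, its action on $\res(\Omega/G_F^a)$ gives $\det g=1$, and then it acts trivially on $R(G_F)_d$. This space contains $R(F)_1\otimes R(y_1^d+\dots+y_m^d)_{d-1}$. The second factor is nonzero, because $m(d-2)\ge d-1$. The first is the space of linear forms in $x$. So $g=1$.
\end{proof}

Let $\tilde U\to U_{\bar\Q}$ be the finite \'etale cover parameterizing bases of $\bH/3\bH$. By Lemma \ref{lm:faithful}, $\GL_n$ acts on the affine variety $\tilde U$ with trivial stabilizers. Set $\tilde M=\Spec\cO(\tilde U)^{\GL_n}$. By Luna's slice theorem, $\tilde U\to\tilde M$ is a $\GL_n$-torsor. Since $\GL_n$ is reductive, the morphism $\tilde M\to M_{\bar\Q}$ is finite. The equivariant variation $\bH$ descends to a variation on $\tilde M_\C$, still denoted by $\bH$, whose monodromy is trivial modulo $3$.

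\begin{proof}[Proof of Theorem \ref{thm:drop}]
Assume the contrary, so that $\Mon(D)^0=\Mon(Z)^0$. We first extend $\bH$ across $D^\circ$. The local monodromy $\tau$ around $D$ is quasi-unipotent and trivial modulo $3$, hence unipotent. So $\tau\in\Mon(Z)^0$. It commutes with $\Gamma_D$, so it is central in $\Mon(Z)^0$. By Fact \ref{ft:andre} this group is semisimple, whence $\tau=1$. By Fact \ref{ft:schmid} \ref{it:ext}, $\bH$ extends to $Z^+=Z\cup D^\circ$. The monodromy groups of this extension on $Z^+$ and on $D^\circ$ are $\Mon(Z)$ and $\Mon(D)$ respectively.

Apply Fact \ref{ft:andre} on $D^\circ$. As $\varphi(D)\not\subset\cE$, there is a point $p\in D^\circ$ with $\varphi(p)\notin\cE$ and
\[\Mon(Z)^0=\Mon(D)^0\subset\MT(\bH_p).\]
Let $W$ be a rational Hodge substructure of $\bH_p$. The orthogonal projector onto $W$ commutes with $\MT(\bH_p)$, hence with $\Mon(Z)^0$. So it extends to a global flat endomorphism on a connected finite \'etale cover of $Z^+$. By Fact \ref{ft:schmid} \ref{it:fixed}, we obtain the following property.
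\begin{itemize}
\item[$(*)$] Every rational Hodge substructure of $\bH_p$ remains a Hodge substructure under parallel transport to the points of $Z^+$ near $p$.
\end{itemize}

Choose an algebraic curve in $Z^+$ through $p$, transverse to $D^\circ$. Its generic point lifts to $\tilde U$, because $\GL_n$-torsors over a field are trivial. This gives a smooth form over the function field of the curve. By semistable reduction in geometric invariant theory \cite[Lemma~5.3]{Mum}, after a finite base change and a change of variables in $\GL_n$, the form is regular at a point above $p$ and has semistable value there. In a local parameter $t$ at that point, we get a holomorphic family $(F_t)$ with $F_t\in U$ for $t\ne0$ and $[F_0]=\varphi(p)$.

Since $\varphi(p)\notin M\cup\cE$, the form $F_0$ is neither smooth nor exact. By equivariance, the variation $(\bH_{F_t})_{t\ne0}$ is pulled back from $Z^+$, along a map from the disc sending $0$ to $p$. So its monodromy is trivial, and its limit is $\bH_p$. Theorem \ref{thm:degeneration} now contradicts $(*)$.
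\end{proof}

\subsection{Finiteness}
\begin{proof}[Proof of Theorem \ref{thm:main}]
On $M(\bar\Q)$, set
\[h_\cE=h(J_0:\dots:J_q)-h(J_0:\dots:J_s).\]
For $F\in U(\cO_{K,S})$ and $v\notin S$, all $J_i(F)$ are $v$-integral and $J_0(F)$ is a $v$-adic unit. So $\lambda_{\cE,v}(F)=0$ for such $v$, and $h_\cE(F)=\sum_{v\in S}\lambda_{\cE,v}(F)$.

Suppose that \eqref{eq:main} fails. Then there are $F_i\in U(\cO_{K,S})$ with
\begin{equation}\label{eq:contra}
\frac{h(F_i)}{1+h_\cE(F_i)}\longrightarrow\infty.
\end{equation}
Lift $F_i$ to $\tilde U$, and let $p_i$ be its image in $\tilde M$. By Fact \ref{ft:integral}, the $p_i$ form an integral set. After passing to a subsequence, $(p_i)$ is generic in an irreducible closed subvariety $Z_0\subset\tilde M$. As $h(F_i)\to\infty$, one has $\dim Z_0>0$.

Since $Z_0\to M$ is finite, resolution of singularities gives a smooth projective variety $\bar Z$ and a morphism $\varphi:\bar Z\to\bar M$, such that $Z=\varphi^{-1}(M)$ is proper and birational over $Z_0$, and $\bar Z\setminus Z$ is a simple normal crossing divisor. Discarding finitely many terms, view $(p_i)$ as a generic sequence in $Z$. It is integral by Fact \ref{ft:integral} \ref{it:functor}. Write
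\[A=\mathrm{div}(\varphi^*J_0)=\sum_Da_DD,\qquad a_D>0,\]
where $D$ runs through the components of $\bar Z\setminus Z$. As $\varphi$ is generically finite onto its image, $A$ is big. Moreover, $h_A(p_i)=h(F_i)+O(1)$. Set $a_*=\sum_Da_D$. We bound each $h_D(p_i)$.
\begin{itemize}
\item Assume $\varphi(D)\subset\cE$. Then $\varphi^*J_0,\dots,\varphi^*J_s$ are sections of $\cO(A-D)$ without common zero on $Z$. So $h(J_0:\dots:J_s)\le h_{A-D}+O(1)$ on $Z(\bar\Q)$. Hence $h_D(p_i)\le h_\cE(F_i)+O(1)$.
\item Assume $\varphi(D)\not\subset\cE$. By Theorem \ref{thm:drop}, Proposition \ref{prop:approx} applies to $D$. Hence $h_D(p_i)\le h(F_i)/(2a_*)+O(1)$.
\end{itemize}
Summing with the coefficients $a_D$, one gets
\[h(F_i)\le a_*\,h_\cE(F_i)+\tfrac12h(F_i)+O(1).\]
This contradicts \eqref{eq:contra}, and proves \eqref{eq:main}.

In Part \ref{it:nbhd}, each $\lambda_{\cE,v}$ is bounded outside $B_v$, because $\bar M(K_v)$ is compact. In Part \ref{it:subvar}, $J_0,\dots,J_s$ have no common zero on the given projective variety, so $h_\cE$ is bounded there. In both cases, \eqref{eq:main} and Northcott's theorem leave finitely many points $[F]\in M(K)$, that is, finitely many $\GL_n(\bar\Q)$-orbits.

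Fix $F'\in U(\cO_{K,S})$ in one of these orbits. The orbit is closed in $U$, and the orbit map from $\GL_n$ is finite \'etale. By Fact \ref{ft:integral}, there is a finite Galois extension $L/K$ such that every $F\in U(\cO_{K,S})$ in this orbit is $\GL_n(L)$-equivalent to $F'$. The $\GL_n(K)$-orbit of $F$ is then determined by a class in $H^1(\mathrm{Gal}(L/K),\mathrm{Stab}(F')(L))$, which is a finite set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:linear}]
Set $e=\lceil d/n\rceil$ and $\rho=\lfloor2n/d\rfloor$. Having multiplicity at least $e$ at a given point imposes $\binom{e+n-2}{n-1}$ independent conditions on a form. Being singular at a given point, with Hessian of rank at most $\rho$, is a condition of codimension $n+\binom{n-\rho}2$. Let the point vary in $\bP^{n-1}$. One of the two resulting closed loci has codimension at least $c(n,d)$, so a general $P$ avoids it. By Fact \ref{ft:saito} \ref{it:ts}, every member $X$ of $P$ then has $\ta(X)>n/d$.

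By Proposition \ref{prop:minexp}, no member of $P$ is exact. By \cite[Thm.~A]{Par} (see also \cite{Lee} for $d>n$), the inequality $\ta(X)>n/d$ implies that $X$ is stable. So there is a morphism $P\to\bar M$. It is finite, since it pulls back an ample line bundle to an ample one. The fiber of the GIT quotient over a stable point is a single orbit, so the image of $P$ is disjoint from $\cE$.

An integral subset of $P\setminus\{\Delta=0\}$ is represented by forms in $U(\cO_{K,S})$, for some $K$ and $S$ with $\cO_{K,S}$ principal. By Theorem \ref{thm:main} \ref{it:subvar}, its image in $\bar M$ is finite. Hence the subset is finite.
\end{proof}

\end{document}
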